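\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{\sc Theorem}[section]
\newtheorem{lem}[thm]{\sc Lemma}
\newtheorem{pro}[thm]{\sc Proposition}
\newtheorem{cor}[thm]{\sc Corollary}
\theoremstyle{definition}
\newtheorem*{dei}{\sc Definition}
\newtheorem*{rem}{\sc Remark}
\newtheorem*{ex}{\sc Examples}

\newcommand{\A}{\mathcal{A}}
\newcommand{\vA}{\vec{\mathcal{A}}}
\newcommand{\vZ}{\vec{Z}}
\newcommand{\Qo}{\mathcal{Q}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\U}{\mathfrak{U}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\av}{\mathrm{av}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title[Lie bialgebras and the Goussarov--Polyak--Viro conjecture]
{\bf The prop of Lie bialgebras and the Goussarov--Polyak--Viro conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

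\begin{document}

\begin{abstract}
The finite type invariants of knots are governed by trivalent graphs, and those of virtual knots by the directed graphs of the prop of Lie bialgebras. We construct a Kontsevich integral for virtual knots, which shows that every weight system on arrow diagrams integrates. We then disprove the conjecture of Goussarov, Polyak and Viro: in every degree $n\ge 9$, some Vassiliev invariant extends to no finite type invariant of long virtual knots.
\end{abstract}

\maketitle

\section*{Introduction}

In 1993, M. Kontsevich identified the rational Vassiliev invariants of knots with the linear forms on a space $\A$ of chord diagrams (\emph{cf.} \cite{Ko, BN}). This space is also spanned by trivalent graphs, the Jacobi diagrams, which form the top degree of a graph homology. These graphs are the operations of a prop, that of Lie algebras with an invariant scalar product (\emph{cf.} V. Hinich and A. Vaintrob \cite{HV}).\\

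Lie bialgebras lead to directed graphs. B. Vallette made their prop a main example of his Koszul duality \cite{Va}. He described its normal form, singled out its involutive quotient, where the bracket kills the cobracket, and proposed such props as a tool for graphs of positive genus. The involutive quotient was later shown to be Koszul by R. Campos, S. Merkulov and T. Willwacher \cite{CMW}. Since the double of a Lie bialgebra has an invariant scalar product, every undirected graph gives a sum of directed ones. One would like to know whether involutive Lie bialgebras detect, in this way, all the graphs that matter for knots.\\

This question has a well known topological form. M. Goussarov, M. Polyak and O. Viro \cite{GPV} defined finite type invariants for the virtual knots of L. Kauffman \cite{Ka}. Their symbols are linear forms on a space $\vA$ of arrow diagrams, whose relations are those of an $r$-matrix with involutive cobracket (\emph{cf.} M. Polyak \cite{Po}). Summing over the directions of the chords gives the \emph{averaging map}
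$$\av\ :\ \A=\textrm{chord diagrams}\ \longrightarrow\ \vA=\textrm{arrow diagrams}.$$
Two conjectures have guided the subject. The \emph{integration conjecture} says that every linear form on $\vA$ is the symbol of an invariant (\emph{cf.} \cite{Po, BHLR}). The \emph{Goussarov--Polyak--Viro conjecture} says that every Vassiliev invariant extends to a finite type invariant of long virtual knots \cite[Conjecture 3.C]{GPV}.\\

The first one was checked by computer up to degree five by D. Bar-Natan, I. Halacheva, L. Leung and F. Roukema \cite{BHLR}. Its analogue for the welded quotient is due to D. Bar-Natan and Z. Dancso \cite{BD}. The second one is known in low degree (\emph{cf.} \cite{GPV, IKT}) and for the coefficients of the Conway polynomial (\emph{cf.} \cite{CKR}). Every Vassiliev invariant has a Gauss diagram formula \cite{GPV}, which is explicit for the HOMFLYPT polynomial \cite{CP}, but such a formula need not be invariant on virtual knots.\\

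In this article, we prove the first conjecture over $\mathbb{Q}$ (Corollary~\ref{integration}) and we disprove the second one. The main result is Theorem~\ref{main}: \emph{for every simple Lie algebra other than $\mathfrak{sl}_2$, every non-trivial irreducible representation and every $n\ge 9$, the $n^{\rm th}$ coefficient of the quantum invariant does not extend to a finite type invariant of long virtual knots, of any degree.} This applies in particular to coefficients of the HOMFLYPT polynomial.\\

The first step is to build a Kontsevich integral for virtual knots. The idea of deriving it from the quantization of P. Etingof and D. Kazhdan \cite{EK} goes back to A. Haviv \cite{Ha} and D. Bar-Natan (\emph{cf.} \cite{BD}). The obstacle is that a quantum group gives invariants which depend on rotation numbers (\emph{cf.} A. Brochier \cite{Br}), and a virtual knot has none. We use the normal form of the prop of Lie bialgebras to compute the Drinfeld element exactly, and we find that this dependence disappears in $\vA$. The Goussarov--Polyak--Viro conjecture over $\mathbb{Q}$ then becomes equivalent to the injectivity of $\av$.\\

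The second step is to find an element in the kernel of $\av$. The strange formula of Freudenthal and de Vries shows that the closed theta graph vanishes for the $r$-matrices in question. Closed graphs play no role for knots, so we need to apply this formula inside a connected graph with legs. We construct a connected combination of Jacobi diagrams of genus $6$ which behaves as an invariant scalar product (Theorem~\ref{form}). It is suggested by the cubic relation of P. Vogel \cite{Vo} and is close to the relations between ladders of J. Kneissler \cite{Kn}. We need an identity with five free legs, and we prove it directly.\\

We do not know whether $9$ is the smallest degree of a counterexample. Our diagrams vanish for $\mathfrak{sl}_2$, so the case of the Jones polynomial remains open.

\section*{Conventions}

We work over $\mathbb{Q}$. Spaces of diagrams on strands are graded and completed, and a linear form on such a space is assumed to vanish in large degree.

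\subsection{Props}
We allow direct summands and countable direct sums of the objects of a prop. Hence symmetric and enveloping algebras make sense.

\subsection{Variables}
We write the operations of a prop with variables. A repeated variable stands for the symmetrization of the corresponding inputs. Every such formula is an identity between linear combinations of graphs.

\subsection{Scalar products}
For a Lie algebra $\g$ with an invariant scalar product $\la\, ,\ra$, the inverse tensor is written $\Omega=\sum e\otimes e$. The letters $e$ and $f$ are reserved for such sums. We identify $\g\otimes\g$ with the operators on $\g$ by $(x\otimes y)v=\la y,v\ra x$, and we put $x\wedge y=x\otimes y-y\otimes x$. The adjoint action of $z$ on a tensor $X$ is denoted $z\cdot X$.

\section{Props and diagrams}

In this section, we recall the two spaces of diagrams and relate them to props.

\subsection{Jacobi diagrams}

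\begin{dei}[Jacobi diagram]
A \emph{Jacobi diagram} is a graph with trivalent vertices, each with a cyclic order of its edges, and univalent vertices, called \emph{legs}. These diagrams are taken modulo the antisymmetry and IHX relations. A linear combination is called \emph{connected} if all its diagrams are connected and have a trivalent vertex.
\end{dei}

Jacobi diagrams are the operations of the prop generated by a Lie algebra $\g$ with a non-degenerate invariant scalar product. A trivalent vertex is the form $\la [x,y],z\ra$.

Let $\Lambda$ be the space of connected combinations with three legs which are totally antisymmetric. We use the following result of P. Vogel \cite{Vo}: \emph{the insertion of an element of $\Lambda$ at a trivalent vertex of a connected diagram does not depend on the vertex}. Thus $\Lambda$ is a commutative algebra which acts on connected combinations. It contains an element $t$ such that
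\begin{equation}\label{t}
\sum [[e,x],[e,y]]=-t\,[x,y], \qquad \sum [e,[e,[x,y]]]=2t\,[x,y].
\end{equation}

Let $\A$ be the space of chord diagrams on an oriented line, modulo the four-term relation and the diagrams with an isolated chord. A connected Jacobi diagram with its legs on the line gives an element of $\A$, by expanding brackets into commutators. Its degree is half its total number of vertices.

We denote by $Z(K)\in\A$ the Kontsevich integral of a long knot $K$. The map $U\mapsto U\circ Z$ is a bijection from the linear forms on $\A$ to the rational Vassiliev invariants. It preserves the degree, and the top component of $U$ is the symbol of $U\circ Z$ (\emph{cf.} \cite{Ko, BN, LM}).

\subsection{Arrow diagrams}

\begin{dei}[Arrow diagram]
An \emph{arrow diagram} is a finite set of directed chords on oriented strands. Its degree is the number of arrows. We denote by $\vA_n$ the space of arrow diagrams on $n$ strands, modulo two local relations.
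\begin{itemize}
\item[(6T)] $[r_{12},r_{13}]+[r_{12},r_{23}]+[r_{13},r_{23}]=0$, where $1,2,3$ are disjoint segments of the strands and $r_{ij}$ is an arrow with its tail on $i$ and its head on $j$.
\item[(FI)] A diagram containing an arrow with adjacent ends is zero.
\end{itemize}
Concatenation makes $\vA_n$ an algebra. We write $\vA=\vA_1$.
\end{dei}

Put $\Omega_{12}=r_{12}+r_{21}$. Adding two relations (6T) gives
\begin{equation}\label{inv}
[\Omega_{12},\, r_{13}+r_{23}]=0, \qquad [\Omega_{12},\, r_{31}+r_{32}]=0.
\end{equation}
Hence, replacing every chord by $\Omega$ defines a graded map $\av:\A\to\vA$.

\begin{dei}[The prop $\Qo$]
The prop $\Qo$ is generated by a Lie algebra $\dd$ and a tensor $r=\sum a_i\otimes b_i\in\dd\otimes\dd$. The relations say that $r$ satisfies the classical Yang--Baxter equation, that $\Omega=r+r_{21}$ is invariant and that $\sum[a_i,b_i]=0$.
\end{dei}

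The cobracket $x\mapsto x\cdot r$ makes $\dd$ a quasitriangular Lie bialgebra. It is involutive by the last relation.

\begin{lem}\label{realization}
$ $
\begin{enumerate}
\item Every operation of $\Qo$ without input and with values in $(U\dd)^{\otimes n}$ defines an element of $\vA_n$. The tensor $r$ gives an arrow, and the product of two factors gives the concatenation of two strands.
\item Divide the legs of a Jacobi diagram into inputs and outputs, with at least one output in each component. This defines an operation of $\Qo$, compatibly with composition and with the antisymmetry and IHX relations.
\end{enumerate}
For a diagram without input whose legs are put on a line, these two constructions together give the map $\av$.
\end{lem}

\begin{proof}
(1) An operation without input and with values in $\dd^{\otimes m}$ consists of $m$ Lie words in the ends of some copies of $r$. We expand them into commutators on $m$ strands. The Lie relations are respected. The Yang--Baxter equation becomes (6T), and the last relation of $\Qo$ follows from (FI). The invariance of $\Omega$ under a Lie word follows from its invariance under the letters, which is (\ref{inv}). Concatenating strands respects the relations of $U\dd$.

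(2) This is part of \cite{HV}, and we recall the argument. Choose an output adjacent to a trivalent vertex, read this vertex as a bracket and remove it. Its two other edges become outputs. At the end, we read an edge from an input to an output as the identity, and an edge between two outputs as $\Omega$.

Removals of different vertices commute. The two ways to remove a vertex adjacent to two outputs agree by the invariance of $\Omega$. By induction, the result does not depend on the choices, and it is therefore compatible with composition. For an IHX relation, we remove other vertices until one of its four ends is an output. It then becomes the Jacobi identity.
\end{proof}

\subsection{Virtual knots}

\begin{dei}[Long virtual knot]
A \emph{Gauss diagram} is a finite set of signed arrows on an oriented line. A diagram of a long knot gives one, with an arrow from the upper to the lower branch of each crossing. A \emph{long virtual knot} is a Gauss diagram modulo the local moves induced by all the oriented Reidemeister moves.
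\end{dei}

\begin{dei}[Finite type invariant]
A \emph{semi-virtual} arrow is the formal difference between an arrow and its absence. An invariant of long virtual knots is of \emph{finite type}, of degree at most $n$, if it vanishes on the diagrams with more than $n$ semi-virtual arrows.
\end{dei}

Let $v$ be of degree at most $n$. Consider a diagram with exactly $n$ semi-virtual arrows, of signs $\varepsilon_1,\ldots,\varepsilon_n$, and let $D$ be the arrow diagram which they form. The value of $v$ on it is $\varepsilon_1\cdots\varepsilon_nW(D)$, for a linear form $W$ on the degree $n$ part of $\vA$ (\emph{cf.} \cite{GPV, Po}). This form is the \emph{symbol} of $v$.

\section{Quantization and the Drinfeld element}

We recall the quantization of Lie bialgebras at the level of props, and we compute its Drinfeld element.

\subsection{Drinfeld--Yetter modules}

A \emph{Drinfeld--Yetter module} over a Lie bialgebra $(\bb,\mu,\delta)$ is an object $V$ with an action $\pi:\bb\otimes V\to V$ and a coaction $\pi^*:V\to\bb\otimes V$. They satisfy the relations which, for $\bb$ of finite dimension, define a module over the double of $\bb$.

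\begin{dei}[Universal algebras]
Consider the coloured prop generated by a Lie bialgebra $\bb$ and Drinfeld--Yetter modules $V_1,\ldots,V_n$, completed with respect to the number of cobrackets and coactions. We denote by $\U_n$ the algebra of endomorphisms of $V_1\otimes\cdots\otimes V_n$. Substituting $V_1\otimes V_2$ for $V_1$ gives a morphism of algebras $\Delta:\U_1\to\U_2$.
\end{dei}

An arrow stands for a coaction followed by an action. An arrow diagram is \emph{normally ordered} if, on each strand, all the tails come before all the heads. Every operation of the prop of Lie bialgebras has a normal form, with the cobrackets before the brackets (\emph{cf.} \cite{EE} and \cite[Section 8]{Va}). It has the following consequence, due to B. Enriquez \cite{En} (see also A. Appel and V. Toledano Laredo \cite{ATL2}): \emph{the normally ordered diagrams form a basis of $\U_n$ in each degree}.

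Let $\kappa=\pi\pi^*\in\U_1$. We have $\Delta(\kappa)=\kappa_1+\kappa_2+\Omega_{12}$. The second part of the next lemma is taken from \cite{ATL2}.

\begin{lem}\label{universal}
$ $
\begin{enumerate}
\item If $x\in\U_1$ is homogeneous of positive degree and $\Delta(x)=x_1+x_2$, then $x=0$.
\item The element $\kappa_1+\kappa_2$ is central in $\U_2$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Write $x$ in the normally ordered basis. The part of $\Delta(x)$ with all the tails on the first strand and all the heads on the second one determines $x$. This part of $x_1+x_2$ is zero.

(2) Let $D=-\frac12\mu\delta$. Composing the Drinfeld--Yetter relation with $\pi$, or with $\pi^*$, gives
$$\kappa\pi-\pi(1\otimes\kappa)=\pi(D\otimes 1),\qquad
(1\otimes\kappa)\pi^*-\pi^*\kappa=-(D\otimes 1)\pi^*.$$
When we move $\kappa_1+\kappa_2$ through a diagram, the head and the tail of each arrow therefore give opposite terms.
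\end{proof}

\subsection{The theorem of Etingof and Kazhdan}

For a Yetter--Drinfeld module over a Hopf algebra $B$, we write the coaction $v\mapsto v_{-1}\otimes v_0$. The braiding $\beta(v\otimes w)=v_{-1}w\otimes v_0$ is $B$-linear. We use the following theorem of \cite{EK}, in the form for props given in \cite{ATL1}.

\begin{thm}[Etingof--Kazhdan]\label{EK}
There exist a rational Drinfeld associator $\Phi$ and the following data in the completed props above:
\begin{itemize}
\item a Hopf algebra $B$, with underlying object the symmetric algebra of $\bb$;
\item a structure $V^q$ of Yetter--Drinfeld module over $B$ on the object $V$, whose coaction is trivial in degree $0$;
\item an element $J\in\U_2$ with constant term $1$.
\end{itemize}
They make $V\mapsto V^q$ a braided monoidal functor. That is, $J$ is an isomorphism $V_1^q\otimes V_2^q\to(V_1\otimes V_2)^q$, equal to $1$ when one module is trivial, and
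$$J_{1,23}\,J_{2,3}=\Phi(\Omega_{12},\Omega_{23})\,J_{12,3}\,J_{1,2},\qquad
\beta=(12)\circ R \quad\textrm{with}\quad R=J_{2,1}^{-1}\,e^{\Omega_{12}/2}\,J_{1,2}.$$
\end{thm}

\begin{rem}
If one starts from right comodules, the antipode turns them into left comodules. This inverts the braiding, which is compensated by changing the signs of $\delta$ and $\pi^*$.
\end{rem}

Every module over a quasitriangular Lie bialgebra is a Drinfeld--Yetter module, with coaction given by $r$. Take $\bb=\dd$ and $V_i=U\dd$ in $\Qo$. The elements of $\U_n$ commute with right multiplications, so they act as left multiplications. Lemma~\ref{realization} then gives morphisms of algebras $\U_n\to\vA_n$ which send arrows to arrows. We keep the notations $J$ and $R$ for the images.

We have $R(v\otimes w)=v_0\otimes v_{-1}w$, so no edge of $R$ goes from the second strand to the first one. Since $R_{21}R=1+\Omega_{12}+\cdots$, we get
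\begin{equation}\label{first}
R=1+r_{12}+(\textrm{terms of degree}\ge 2)\qquad\textrm{in }\vA_2 .
\end{equation}

\subsection{The Drinfeld element}

Following V. Drinfeld \cite{Dr}, we define $u\in\U_1$ by $u(v)=S(v_{-1})v_0$, where $S$ is the antipode of $B$.

\begin{pro}\label{drinfeld}
We have $u=e^{-\kappa}$ in $\U_1$.
\end{pro}

\begin{proof}
The antipode relation gives
$$S(v_{-1})\cdot\beta(v_0\otimes w)=S(v_{-2})v_{-1}w\otimes S(v_{-3})v_0=w\otimes u(v).$$
On the tensor product of two Yetter--Drinfeld modules, the formula for $u$ gives the map $u'(v\otimes w)=S(w_{-1})S(v_{-1})\cdot(v_0\otimes w_0)$. We use the $B$-linearity of $\beta$ and the previous identity twice:
$$\beta u'(v\otimes w)=S(w_{-1})\cdot(w_0\otimes u(v)),\qquad
\beta^2u'(v\otimes w)=u(v)\otimes u(w).$$
By Theorem~\ref{EK}, we have $\Delta(u)=Ju'J^{-1}$ and $\beta^2=J^{-1}e^{\Omega_{12}}J$. Hence
$$\Delta(u)=e^{-\Omega_{12}}\,J\,u_1u_2\,J^{-1}.$$
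Put $x=e^{\kappa}u$. Lemma~\ref{universal} (2) gives $\Delta(x)=Jx_1x_2J^{-1}$. The constant term of $x$ is $1$. If $x\neq1$, the term of lowest degree of $x-1$ contradicts Lemma~\ref{universal} (1).
\end{proof}

For $x\in\vA$, let $k(x)\in\vA$ be obtained by following the first strand of $R$, then $x$, then the second strand of $R$.

\begin{cor}\label{kink}
The equation $k(x)=1$ has the unique solution $x=1$ in $\vA$.
\end{cor}

\begin{proof}
The identity $v_{-1}\,u(v_0)=v_{-2}S(v_{-1})v_0=v$ gives $k(u)=1$. By Proposition~\ref{drinfeld} and (FI), the image of $u$ in $\vA$ is $1$. The linear map $k$ is injective, since $k-\id$ raises the degree.
\end{proof}

\section{A Kontsevich integral for virtual knots}

We deduce the integration conjecture from the previous section, together with a criterion for a Vassiliev invariant to extend.

\subsection{The universal invariant}

\begin{dei}[The invariant $\vZ$]
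Let $G$ be a Gauss diagram. We replace each arrow of sign $\pm$ by $R^{\pm1}$, with the first strand at its tail and the second strand at its head. The result is denoted $\vZ(G)\in\vA$. The same definition applies to the Gauss diagram of any oriented tangle diagram.
\end{dei}

\begin{thm}\label{integral}
The series $\vZ$ is an invariant of long virtual knots. For every classical long knot $K$, we have $\vZ(K)=\av(Z(K))$.
\end{thm}

\begin{proof}
Let $\mathbf{C}$ be the category whose objects are the words in $+$ and $-$, and whose morphisms are the series of chord diagrams on compact oriented $1$-manifolds, modulo the relations of $\A$. Let $\vec{\mathbf{C}}$ be the analogous category of arrow diagrams, with its strict symmetric monoidal structure. We endow $\mathbf{C}$ with the associator $\Phi$ and the braiding $(12)\circ e^{\Omega_{12}/2}$. By \cite{LM, KT}, there is a monoidal functor from parenthesized oriented tangles to $\mathbf{C}$, which sends the upward positive crossing to this braiding and a long knot $K$ to $Z(K)$. Framings play no role, since isolated chords vanish.

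For two words $w$ and $w'$, we cable the strands of $J$ in the algebras $\U_n$, send the result to $\vA_n$, and reverse the strands marked $-$, with a sign for each arrow end on them. This gives an automorphism $J_{w,w'}$ of $ww'$ in $\vec{\mathbf{C}}$. Each of its arrow ends is summed over all the strands of $w$, or of $w'$. By (\ref{inv}), such a sum slides through the average of any chord diagram. Hence $J_{w,w'}$ is natural on $\mathbf{C}$. By Theorem~\ref{EK}, it makes $\av:\mathbf{C}\to\vec{\mathbf{C}}$ a monoidal functor.

We compose the two functors and conjugate by the iterates of $J$. This gives a strict monoidal functor $F$ from oriented tangles to $\vec{\mathbf{C}}$. It sends the upward positive crossing to $(12)\circ R$, and $F(K)=\av(Z(K))$.

The images of the four oriented caps and cups are arcs carrying invertible elements of $\vA$. By the zigzag relations, the two leftward ones are inverse to each other, and so are the two rightward ones. Conjugating $F$ by an automorphism of the object $-$, we may assume that the leftward ones are $1$. This changes neither $F(K)$ nor the upward crossings. Let $g$ and $g^{-1}$ be the rightward ones.

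Consider the positive curl on an upward strand which passes first through the upper branch of its crossing. Its loop has one leftward and one rightward extremum, so its image is $k(g^{\pm1})$. The curl is isotopic to a straight strand. Hence $g=1$ by Corollary~\ref{kink}.

Every oriented tangle diagram is planar isotopic to one whose crossings all point upward, and this does not change its Gauss diagram. Since caps and cups now carry $1$, the functor $F$ agrees with $\vZ$ on all tangle diagrams. In particular, the two sides of any oriented Reidemeister move have the same value in $\vA_1$, $\vA_2$ or $\vA_3$. These identities can be inserted in any arrow diagram. Hence $\vZ$ is invariant under the moves on all Gauss diagrams.
\end{proof}

\subsection{Integration and extension}

\begin{cor}[Integration]\label{integration}
The map $W\mapsto W\circ\vZ$ is a bijection from the linear forms on $\vA$ to the rational finite type invariants of long virtual knots. If $W$ is homogeneous of degree $n$, it is the symbol of $W\circ\vZ$.
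\end{cor}

\begin{proof}
A semi-virtual arrow is replaced by $R^{\pm1}-1$. By (\ref{first}), the value of $\vZ$ on a diagram with $n$ semi-virtual arrows is $\varepsilon_1\cdots\varepsilon_nD$ plus terms of higher degree. This proves the last assertion and the injectivity. If $v$ has degree at most $n$ and symbol $W$, then $v-W\circ\vZ$ has degree at most $n-1$. The surjectivity follows by induction.
\end{proof}

\begin{rem}
The arguments are local, so they also apply to round virtual knots and to virtual links.
\end{rem}

\begin{cor}[Extension criterion]\label{criterion}
Let $U$ be a linear form on $\A$. The following assertions are equivalent.
\begin{enumerate}
\item The invariant $U\circ Z$ extends to a finite type invariant of long virtual knots.
\item It has such an extension of the same degree.
\item The form $U$ vanishes on the kernel of $\av$.
\end{enumerate}
\end{cor}

\begin{proof}
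By Theorem~\ref{integral}, the restriction of $W\circ\vZ$ to classical knots is $(W\circ\av)\circ Z$. Hence (1) means that $U=W\circ\av$ for some $W$. Since $\av$ is graded, this is equivalent to (3), and $W$ can be chosen of the same degree as $U$.
\end{proof}

\section{An invariant scalar product of genus six}

This section takes place in the prop of Jacobi diagrams. We construct a connected endomorphism $E$ of $S^2\g$ such that $E(z\cdot X)=0$.

\subsection{Ladders}

\begin{dei}[The module $\F$]
Let $\F$ be the $\Lambda$-module of connected combinations $b(x,y;u,v)$ with four legs which are symmetric in $x,y$, in $u,v$, and under the exchange of the two pairs. We view $b$ as a self-adjoint endomorphism of $S^2\g$. It sends $\frac12(x\otimes y+y\otimes x)$ to the operator $b(x,y)$ such that $\la u,b(x,y)v\ra=b(x,y;u,v)$. We define $\theta:\F\to\F$ by
$$(\theta b)(x,x;y,y)=b(x,y;x,y).$$
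\end{dei}

The total symmetrization of $b$ is $\frac13(b+2\theta b)$. The basic element of $\F$ is
$$\psi(x,x)=-\sum[e,x]\otimes[e,x]=\ad_x^2,\qquad \psi(x,x;y,y)=-\la[x,y],[x,y]\ra .$$
Its powers are the \emph{ladders}. On a connected diagram, the Casimir operator of two legs acts as $4t-2\psi$. Hence $\psi$ commutes with every element of $\F$.

\begin{lem}\label{ladder}
For every $b\in\F$, there is an element $\lambda(b)$ of $\Lambda$ such that
\begin{equation}\label{lambda}
\sum b(e,y;x,[e,z])=\lambda(b)\,\la[x,y],z\ra .
\end{equation}
Moreover, we have
\begin{equation}\label{rec}
\theta(\psi b)=(2t-\psi)\left(\theta b-\tfrac12 b\right)+\lambda(b)\,\psi .
\end{equation}
\end{lem}

\begin{proof}
The tensor $\sum e\otimes[e,z]$ is antisymmetric, so the left side of (\ref{lambda}) is antisymmetric in $x,y$. The invariance of $b$ gives
$$\sum\big(b(e,[e,y];x,z)+b(e,y;[e,x],z)+b(e,y;x,[e,z])\big)=0.$$
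The first term is zero, which gives the antisymmetry in $x,z$. This proves (\ref{lambda}).

Let $\psi_{ij}$ be the operator $-\sum\ad_e\otimes\ad_e$ on the legs $i$ and $j$. Invariance and (\ref{t}) give $(\psi_{12}+\psi_{13}+\psi_{14})b=2tb$. We evaluate this relation on $(x,y;x,y)$ and on $(x,x;y,y)$. With all the elements of $\F$ evaluated on $(x,x;y,y)$, we get
$$\theta(\psi b)+\psi\,\theta b+N=2t\,\theta b,\qquad \psi b+2N'=2tb,$$
where $N=-\sum b([e,y],x;[e,x],y)$ and $N'=-\sum b([e,x],x;[e,y],y)$. The Jacobi identity reads
$$\sum\big([e,x]\otimes[e,y]-[e,y]\otimes[e,x]\big)=\sum e\otimes[[x,y],e].$$
Hence $N-N'=-\sum b(e,x;y,[e,[x,y]])=-\lambda(b)\psi$, and (\ref{rec}) follows.
\end{proof}

We put $\lambda_k=\lambda(\psi^k)$. The definitions and (\ref{t}) give $\theta\psi=-\frac12\psi$ and $\lambda_1=\frac32t$. By (\ref{rec}), we have
\begin{equation}\label{two}
\theta(\psi^2)=\psi^2-\tfrac12t\psi .
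\end{equation}
Therefore $w=\psi^2-\frac13t\psi$ is fixed by $\theta$, so it is totally symmetric. This gives $\lambda(w)=0$ and $\lambda_2=\frac12t^2$. Applying (\ref{rec}) again, we find
\begin{equation}\label{three}
\theta(\psi^3)=-\tfrac12\psi^3+\tfrac32t\psi^2-\tfrac12t^2\psi .
\end{equation}
It follows that the element
$$p=\psi^3-t\psi^2+\tfrac13t^2\psi$$
satisfies $\theta p=-\frac12p$.

\subsection{Curvature tensors}

\begin{dei}[Curvature tensor]
A \emph{curvature tensor} is a connected combination $C(x,y,u,v)$ which is antisymmetric in $x,y$ and in $u,v$, symmetric under the exchange of the two pairs, and whose total antisymmetrization is zero. The last condition is equivalent to the Bianchi identity. We view $C$ as the endomorphism $\widetilde C$ of $\wedge^2\g$ given by $\la u,\widetilde C(x\wedge y)v\ra=C(x,y,u,v)$.
\end{dei}

Every $b\in\F$ gives a curvature tensor
$$C_b(x,y,u,v)=\tfrac23\big(b(x,u;y,v)-b(y,u;x,v)\big).$$
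As in Riemannian geometry, this is a bijection from the elements such that $\theta b=-\frac12b$ to the curvature tensors. Its inverse is $b(x,y;u,v)=\frac12\big(C(x,u,y,v)+C(y,u,x,v)\big)$. We have $C_w=0$ and $C_\psi(x,y,u,v)=-\la[x,y],[u,v]\ra$.

In the next lemma, the brackets are commutators of operators.

\begin{lem}\label{commutator}
Let $b\in\F$ satisfy $\theta b=-\frac12b$. For $X$ and $Y$ in $S^2\g$, we have
$$[bX,\psi Y]-[\psi X,bY]=\widetilde C_b\big([\psi X,Y]-[X,\psi Y]\big).$$
\end{lem}

\begin{proof}
Write $C=C_b$. We begin with five independent variables. By invariance, we can put
$$M=C([z,u],v,x,y)+C(u,[z,v],x,y)=-C([z,x],y,u,v)-C(x,[z,y],u,v).$$
Let $\mathrm{Alt}$ be the signed sum of the four terms obtained by exchanging $x$ with $y$ and $u$ with $v$. The invariance of $C(y,x,u,z)$ under $v$ reads
$$C([y,v],x,u,z)-C([x,v],y,u,z)=C([u,v],z,x,y)+C(u,[z,v],x,y).$$
We antisymmetrize it in $u,v$, and then we exchange the pairs $(x,y)$ and $(u,v)$. This gives
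\begin{align}
\mathrm{Alt}\ C([y,v],x,u,z)&=2C([u,v],z,x,y)+M,\label{A1}\\
\mathrm{Alt}\ C([v,y],u,x,z)&=2C([x,y],z,u,v)-M.\label{A2}
\end{align}
For $(u,v)=(x,y)$, we have $M=0$, and the left side of (\ref{A1}) is $-C([x,y],z,x,y)$ by the Bianchi identity. Hence
\begin{equation}\label{A3}
C([x,y],z,x,y)=0 .
\end{equation}

Now take $X=x\otimes x$, $Y=y\otimes y$ and $z=[x,y]$. We have
$$[\psi X,Y]-[X,\psi Y]=[x,[x,y]]\wedge y+[y,[y,x]]\wedge x=-z\cdot(x\wedge y).$$
So the $(u,v)$ entry of the right side of the lemma is $M$.

By invariance, we have $[\ad_y,b(x,x)]=-2b(x,z)$ and $[\ad_x,b(y,y)]=2b(y,z)$. So the left side of the lemma is
$$2\big(\ad_y\,b(x,z)+b(x,z)\,\ad_y\big)-2\big(\ad_x\,b(y,z)+b(y,z)\,\ad_x\big).$$
Its $(u,v)$ entry is $\mathrm{Alt}\ 2b(x,z;[y,v],u)$, where $\mathrm{Alt}$ leaves $z$ fixed. The Bianchi identity gives
$$2b(x,z;[y,v],u)=2C([y,v],x,u,z)+C([v,y],u,x,z).$$
By (\ref{A1}) and (\ref{A2}), this entry is therefore
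$$M+4C([u,v],z,x,y)+2C([x,y],z,u,v).$$
Since $z=[x,y]$, the second term vanishes by (\ref{A3}) and the third one by antisymmetry.
\end{proof}

\begin{lem}\label{square}
There is an element $s\in\F$ such that $\theta s=-\frac12s$ and $\widetilde C_s=\widetilde C_p^{\,2}$.
\end{lem}

\begin{proof}
For $a,b\in\F$, let $\varpi(a,b)$ be the total antisymmetrization of
$$\sum a(x_1,e;x_2,f)\,b(x_3,e;x_4,f).$$
Up to a non-zero constant, it is the total antisymmetrization of the form of $\widetilde C_a\widetilde C_b$. The form of $\widetilde C_p^{\,2}$ has all the other symmetries of a curvature tensor, so we have to show that $\varpi(p,p)=0$.

The pairing $\varpi$ is symmetric, and $\varpi(w,b)=0$ since $C_w=0$. By (\ref{lambda}), $\varpi(\psi,b)$ is a multiple of the antisymmetrization of $\lambda(b)\la[x_1,x_2],[x_3,x_4]\ra$. It is zero by the Jacobi identity.

By invariance, $p(x,x)$ commutes with $\ad_x$, hence with $\psi(x,x)$. Polarizing once, we get $[p(x_1,x),\psi(x,x)]=[\psi(x_1,x),p(x,x)]$. This identity is cubic in $x$. We replace $x\otimes x\otimes x$ by the totally symmetric tensor $\sum e\otimes w(x_3,e)$, and we obtain
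$$\sum[p(x_1,e),(\psi w)(x_3,e)]=\sum[\psi(x_1,e),(pw)(x_3,e)].$$
Taking the $(x_2,x_4)$ entry and antisymmetrizing gives $\varpi(p,\psi w)=\varpi(\psi,pw)=0$. Since $\psi w=p+\frac23tw-\frac19t^2\psi$, we get $\varpi(p,p)=0$.
\end{proof}

\subsection{The scalar product}

\begin{thm}\label{form}
The connected combination
$$E=\tfrac32t^2\psi^5-(\lambda_3+t^3)\psi^4+(\lambda_5-2t\lambda_4+t^2\lambda_3)\psi^2+\tfrac32ts-\lambda(s)\psi$$
satisfies $E(z\cdot X)=0$ for $z\in\g$ and $X\in S^2\g$.
\end{thm}

The diagrams of $E$ have $4$ legs and $14$ trivalent vertices, so their genus is $6$.

\begin{proof}
Let $\Gamma:S^2\g\otimes S^2\g\to\wedge^2\g$ be the commutator. Put $\psi_1=\psi\otimes1$, $\psi_2=1\otimes\psi$ and $\phi=\psi_1\psi_2(\psi_1+\psi_2-t)$. For $b=p$, Lemma~\ref{commutator} reads
$$\Gamma\circ(\psi_1-\psi_2)\,\phi=\widetilde C_p\circ\Gamma\circ(\psi_1-\psi_2).$$
All the diagrams here are connected, so the position of $t$ does not matter. We apply this identity twice and compare with Lemma~\ref{commutator} for $b=s$. We get
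\begin{equation}\label{six}
\Gamma\circ\big((\psi_1-\psi_2)\phi^2-s\otimes\psi+\psi\otimes s\big)=0,
\end{equation}
where $(\psi_1-\psi_2)\phi^2$ expands into
$$-\psi^2\otimes\psi^5+\psi^2(2t-\psi)\otimes\psi^4+\psi^2(\psi^2-t^2)\otimes\psi^3+\psi^3(\psi-t)^2\otimes\psi^2 .$$

We now join two of the six legs of (\ref{six}) by a bracket. For $X=x\otimes x$ and $b\in\F$, formula (\ref{lambda}) gives
\begin{align*}
\sum\big\la y,\,[X,b(e,y)]\,[e,z]\big\ra
&=\lambda(b)\la x,y\ra\la[x,y],z\ra-b([z,x],y;x,y)\\
&=-\tfrac12\big\la y,\,\big(\theta b-\lambda(b)\big)(z\cdot X)\,y\big\ra .
\end{align*}
Here $\lambda(b)$ is inserted at the vertex which carries $z$. Replace $X$ by $aX$, with $a\in\F$. The diagram becomes connected, so $\lambda(b)$ can be moved into $a$, and we have $z\cdot aX=a(z\cdot X)$. Write $\bar b=\theta b-\lambda(b)$. We have shown that a relation $\Gamma\circ\sum a_j\otimes b_j=0$, with $a_j,b_j\in\F$, implies that $\sum\bar b_j\,a_j$ vanishes on $z\cdot X$.

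It remains to compute this sum for (\ref{six}). By (\ref{rec}), (\ref{three}) and (\ref{two}), we have
\begin{align*}
-\overline{\psi^5}+(2t-\psi)\overline{\psi^4}&=-\tfrac12\psi^5+t\psi^4+\lambda_5-2t\lambda_4,\\
(\psi^2-t^2)\overline{\psi^3}&=-\tfrac12\psi^5+\tfrac32t\psi^4-\tfrac32t^3\psi^2+\tfrac12t^4\psi-\lambda_3(\psi^2-t^2),\\
\psi(\psi-t)^2\,\overline{\psi^2}&=\psi^5-\tfrac52t\psi^4+\tfrac32t^2\psi^3+\tfrac12t^3\psi^2-\tfrac12t^4\psi .
\end{align*}
The sum of these three lines, multiplied by $\psi^2$, gives the first three terms of $E$. The remaining terms of (\ref{six}) give
$$-\bar\psi\,s+\bar s\,\psi=\big(\tfrac12\psi+\tfrac32t\big)s-\big(\tfrac12s+\lambda(s)\big)\psi=\tfrac32ts-\lambda(s)\psi .\qedhere$$
\end{proof}

\section{Counterexamples to the Goussarov--Polyak--Viro conjecture}

We insert $E$ into the theta graph. The result is killed by the averaging map, but it is detected by simple Lie algebras.

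\subsection{The strange formula}

\begin{dei}[The diagrams $D_n$]
For $n\ge9$, consider the connected combination with two legs
$$t^{n-9}\sum E\big([e,f]\otimes[e,f]\big)=-2t^{n-8}E(\Omega).$$
We put its legs on the line, and we denote the result by $D_n\in\A$. It has $2n-2$ trivalent vertices, so its degree is $n$.
\end{dei}

\begin{pro}\label{kernel}
We have $\av(D_n)=0$ for every $n\ge9$.
\end{pro}

\begin{proof}
By Lemma~\ref{realization}, it is enough to compute in $\Qo$. By the same lemma and Theorem~\ref{form}, the formula $(x\,|\,y)=t^{n-9}E(x,y)$ defines a symmetric bilinear operation on $\dd$, with values in $S^2\dd$, such that $([x,y]\,|\,z)=(x\,|\,[y,z])$. Put
$$P=\sum\big([a_i,a_j]\,\big|\,[b_i,b_j]\big),\qquad Q=\sum\big([a_i,b_j]\,\big|\,[b_i,a_j]\big).$$
We apply the antisymmetric operation $([x,y]\,|\,z)$ to the Yang--Baxter equation
$$\sum\big([a_i,a_j]\otimes b_i\otimes b_j+a_i\otimes[b_i,a_j]\otimes b_j+a_i\otimes a_j\otimes[b_i,b_j]\big)=0.$$
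It gives $2P-Q=0$. The Jacobi identity gives
$$P-Q=\sum\big([a_i,b_i]\,\big|\,[a_j,b_j]\big),$$
which is zero by the last relation of $\Qo$. Hence $P=Q=0$. Since $\Omega=r+r_{21}$, we get $\sum([e,f]\,|\,[e,f])=2P+2Q=0$.
\end{proof}

\subsection{Evaluation on a simple Lie algebra}

Let now $\g$ be a complex simple Lie algebra of dimension $d$, with the scalar product for which long roots have square length $2$. The elements of $\Lambda$ act by scalars, and $t$ is the dual Coxeter number. We define $\Pi(X)=\mathrm{tr}(X)\,\Omega$ on $S^2\g$. We have $\psi\Omega=2t\Omega$.

We use the parameters of Vogel (\emph{cf.} \cite{Vo, LaM}). They are numbers $\alpha=-2$ and $\beta,\gamma>0$, with $\alpha+\beta+\gamma=t$. They contain the eigenvalues of $\psi$ on the kernel of $\Pi$, and $d=(\alpha-2t)(\beta-2t)(\gamma-2t)/\alpha\beta\gamma$. In other words,
\begin{equation}\label{cubic}
\psi^3=t\psi^2-\sigma_2\psi+\sigma_3(\id-\Pi),
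\end{equation}
where $\sigma_2=\alpha\beta+\beta\gamma+\gamma\alpha$ and $\sigma_3=\alpha\beta\gamma$. We put
$$\omega=(t+\alpha)(t+\beta)(t+\gamma)=2t^3+t\sigma_2+\sigma_3 .$$
This number is zero only for $t=2$, that is, for $\mathfrak{sl}_2$.

\begin{pro}\label{value}
In $\g$, we have $E(\Omega)=-3t\,\omega\,\sigma_3\,d\;\Omega$.
\end{pro}

\begin{proof}
Formula (\ref{lambda}) makes sense in $\g$ for $\id$ and $\Pi$. It gives $\lambda_0=\lambda(\id)=-\frac12$ and $\lambda(\Pi)=1$. By (\ref{cubic}), we have
$$\lambda_{k+3}=t\lambda_{k+2}-\sigma_2\lambda_{k+1}+\sigma_3\big(\lambda_k-(2t)^k\big).$$
With $\lambda_1=\frac32t$ and $\lambda_2=\frac12t^2$, this gives
$$\lambda_3=\tfrac72t^3-\tfrac32\omega,\qquad
\lambda_4=\tfrac92t^4-2t\omega,\qquad
\lambda_5=\tfrac{23}2t^5-\tfrac{11}2t^2\omega+\tfrac32\sigma_2\omega .$$
Hence the first three terms of $E$ act on $\Omega$ by
$$48t^7-8t^4(9t^3-3\omega)+4t^2\big(6t^5-3t^2\omega+\tfrac32\sigma_2\omega\big)=12t^4\omega+6t^2\sigma_2\omega .$$

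Let $q=\Pi-\id$, so that $\widetilde C_q=\id$ and $\lambda(q)=\frac32$. By (\ref{cubic}), $p$ is the sum of $-\sigma_3q$ and a multiple of $\psi$. The square of $\widetilde C_\psi:x\wedge y\mapsto\ad_{[x,y]}$ is a multiple of $\widetilde C_\psi$. Hence $s$ is the sum of $\sigma_3^2q$ and a multiple of $\psi$. The latter does not contribute to $\frac32ts-\lambda(s)\psi$. So the last two terms of $E$ act on $\Omega$ by
$$\sigma_3^2\big(\tfrac32t(d-1)-3t\big)=\tfrac32t\sigma_3^2(d-3).$$

Applying (\ref{cubic}) to $\Omega$ gives $4t^3+2t\sigma_2-\sigma_3=-\sigma_3d$, that is, $\sigma_3(d-3)=-2\omega$. The total is therefore $3t\omega(4t^3+2t\sigma_2-\sigma_3)=-3t\omega\sigma_3d$.
\end{proof}

\subsection{Quantum invariants which do not extend}

Let $V$ be a non-trivial irreducible representation of $\g$. Consider the quantum invariant of knots attached to $(\g,V)$, with zero framing and equal to $1$ on the unknot. We expand it at $q=e^h$ into $\sum v_nh^n$.

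The coefficient $v_n$ is a rational Vassiliev invariant of degree at most $n$. Up to a non-zero constant, its symbol is the deframed weight system of $(\g,V)$. On a connected Jacobi diagram, this weight system is the scalar by which the corresponding element of $U\g$ acts on $V$ (\emph{cf.} \cite{CDM}).

\begin{thm}\label{main}
Let $\g$ be a simple Lie algebra other than $\mathfrak{sl}_2$, and let $V$ be a non-trivial irreducible representation. For every $n\ge9$, the Vassiliev invariant $v_n$ is not the restriction of any finite type invariant of long virtual knots. In particular, the Goussarov--Polyak--Viro conjecture is false, and the averaging map has a non-zero kernel in every degree $n\ge9$.
\end{thm}

\begin{proof}
Let $c_V\neq0$ be the value of the Casimir element on $V$. By Proposition~\ref{value}, the weight system of $(\g,V)$ takes on $D_n$ the value
$$6\,t^{n-7}\,\omega\,\sigma_3\,d\,c_V\neq0 .$$
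Write $v_n=U\circ Z$. The component of degree $n$ of $U$ is the symbol of $v_n$, so $U(D_n)\neq0$. But $\av(D_n)=0$ by Proposition~\ref{kernel}. We conclude with Corollary~\ref{criterion}.
\end{proof}

\begin{rem}
A non-zero multiple of $v_n$ takes integer values. Hence the conjecture also fails over $\mathbb{Z}$.
\end{rem}

\begin{ex}
$ $
\begin{itemize}
\item For $\mathfrak{sl}_N$, the parameters are $(-2,2,N)$, and
$$E(\Omega)=24\,N^3(N^2-1)(N^2-4)\,\Omega .$$
The standard representation gives a specialization of the HOMFLYPT polynomial. For $N\ge3$, none of its coefficients of degree $n\ge9$ extends.

\item The criterion also gives positive results. Consider $\mathfrak{gl}(m+1|m)$, with basis vectors of alternating parities $\epsilon_j=\pm1$ and with the standard $r$-matrix. The element $\sum[a_i,b_i]$ is the diagonal matrix with entries $\sum_{j>l}\epsilon_j-\sum_{j<l}\epsilon_j=0$.

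Let $V$ be an absolutely irreducible representation of finite dimension. We add a central element $z$ which acts by $1$, and we replace $r$ by $r-\frac12c_V\,z\otimes z$. The action of arrow diagrams on $V$ then satisfies (6T) and (FI), and its composite with $\av$ is the deframed weight system $U$ of $V$. By Corollary~\ref{criterion}, all the homogeneous components of $U\circ Z$ extend. This agrees with the factor $N^2-1$ above, since the superdimension is here $N=1$.
\end{itemize}
\end{ex}

\end{document}
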